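\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\WL}[1]{\mathsf{WL}^{#1}}
\newcommand{\LC}[2]{\mathsf{C}^{#1}_{#2}}
\newcommand{\torso}[2]{#1\llbracket #2\rrbracket}
\newcommand{\id}{\mathsf{id}}

\title{Logarithmic Weisfeiler-Leman Identifies\\ All Graphs with an Excluded Minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Weisfeiler-Leman (WL) algorithm compares graphs by repeatedly refining a
colouring of their vertex tuples. Its dimension governs the total work, and
its number of iterations governs the parallel time.

We prove that every $n$-vertex graph without a $K_h$-minor is identified by the
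WL algorithm of dimension $h^{O(1)}$ in $h^{O(1)}\log n$ iterations. For graphs
of Euler genus $g$, dimension $O(g+1)$ and $O((g+1)\log n)$ iterations suffice.
Grohe and Kiefer (ICALP 2021) obtained a logarithmic bound for planar graphs
and asked about both extensions. It follows that the isomorphism problem for
every proper minor-closed class is in $\mathsf{TC}^1$.
\end{abstract}

\section{Introduction}

The $k$-dimensional Weisfeiler-Leman algorithm $\WL k$, which goes back to
\cite{WL68}, is a basic tool in graph-isomorphism testing. It colours the
$k$-tuples of vertices of a graph and refines the colouring in iterations. It
\emph{distinguishes} two graphs if some colour occurs more often in one than in
the other, and it \emph{identifies} a graph $G$ if it distinguishes $G$ from
every graph not isomorphic to $G$. The algorithm has the same power as
$\LC{k+1}{}$, first-order logic with counting quantifiers and $k+1$ variables,
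and iterations correspond to quantifier depth \cite{CFI92,IL90}.

No fixed dimension identifies all graphs \cite{CFI92}, but a fixed dimension
does suffice for many classes. For planar graphs, the bound $3$ of
\cite{KPS19} was recently lowered to $2$ \cite{GMRV26}. For graphs of Euler
genus $g$, dimension $4g+3$ is enough \cite{GK19}. Grohe \cite{Gro12,Gro17}
proved that every class with an excluded minor has bounded dimension. His proof
fills a monograph, and the bounds it gives are enormous. These results do not
provide a sublinear number of iterations.

In general, linearly many iterations can be necessary \cite{Fur01}, and for
$\WL2$ this is tight \cite{DN26}. Classes on which $O(\log n)$ iterations of a
fixed dimension suffice are of special interest, because their isomorphism
problem is then in the parallel complexity class
$\mathsf{TC}^1\subseteq\mathsf{NC}^2$. This was shown by Grohe and Verbitsky
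\cite{GV06}, who established such a bound for graphs of bounded tree width.
Verbitsky \cite{Ver07} did so for 3-connected planar graphs, and Grohe and
Kiefer \cite{GK21} for all planar graphs. Interval graphs and chordal claw-free
graphs \cite{BGKO23} and graphs of bounded rank width \cite{LRS23} followed.
Grohe and Kiefer asked whether their theorem extends to bounded genus, and they
posed the challenge of bounding the iteration number for classes with an
excluded minor. To our knowledge, both problems have remained open.

\paragraph*{Our results}

We solve both problems. Throughout, $n\ge2$ and logarithms are to base $2$.

\begin{theorem}\label{thm:main}
There is a polynomial $k$ such that, for every $h$, the algorithm $\WL{k(h)}$
identifies every $n$-vertex graph without a $K_h$-minor in at most
$k(h)\log n$ iterations.
\end{theorem}

We prove this in the following logical form.

\begin{theorem}\label{thm:logic}
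There is a polynomial $k$ such that every $n$-vertex graph without a
$K_h$-minor is characterised up to isomorphism by a $\LC{k(h)}{}$-sentence of
quantifier depth at most $k(h)\log n$.
\end{theorem}

The case $h=5$ contains the main theorem of \cite{GK21}. The polynomial bound
on the dimension appears to be new even if the number of iterations is
unrestricted. For surfaces, the same proof gives linear bounds.

\begin{theorem}\label{thm:genus}
The WL algorithm of dimension $O(g+1)$ identifies every $n$-vertex graph of
Euler genus at most $g$ in $O((g+1)\log n)$ iterations.
\end{theorem}

\begin{corollary}\label{cor:tc}
For every fixed $h$, isomorphism of graphs without a $K_h$-minor can be decided
in logspace-uniform $\mathsf{TC}^1$.
\end{corollary}

Logspace isomorphism tests are known for bounded tree width \cite{ES17}, for
bounded genus \cite{EK14}, and for graphs excluding $K_5$ or $K_{3,3}$
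\cite{DNTW09}. We know of no earlier $\mathsf{NC}$ bound for an arbitrary
excluded minor.

The dependence on $n$ in our theorems is optimal, since quantifier depth
$\Omega(\log n)$ is needed to tell a cycle from two cycles of half the length.
Moreover, $\WL k$ fails on certain graphs of maximum degree $3$ and order
$O(k)$ \cite{CFI92}. As these have $O(k)$ edges, the dimension must be
$\Omega(h^2)$ in Theorem~\ref{thm:main} and $\Omega(g)$ in
Theorem~\ref{thm:genus}. The same graphs rule out an extension to excluded
topological subgraphs.

The proof in \cite{GK21} rests on Verbitsky's theorem that three fixed vertices
of a 3-connected planar graph make every vertex definable with logarithmic
quantifier depth. We say that the three vertices \emph{pin} the vertex set.
Outside the plane, 3-connectivity gives no such rigidity. We show instead that
every graph without a $K_h$-minor has a tree decomposition in which each bag is
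pinned by $h^{O(1)}$ vertices (Theorem~\ref{thm:dec}). Its bags and its adhesion
may be large, and it need not be canonical. We can therefore use the Graph Minor
Structure Theorem as it stands, without defining embeddings or vortices in the
logic.

The bags come from curves. If a 3-connected planar piece of the graph keeps a
symmetry after we fix its entry, its exit and its outside, then this symmetry
is a reflection, and the axis of the reflection is pinned
(Section~\ref{sec:planar}). Joining such axes gives a pinned non-contractible
curve through every vertex (Section~\ref{sec:curves}), and any such family of
curves yields a tree decomposition (Section~\ref{sec:along}).
Section~\ref{sec:minors} deals with apices and clique sums, and
Section~\ref{sec:ident} turns the decomposition into a sentence.

\section{Preliminaries}

Graphs are finite and simple, whereas multigraphs may have loops and parallel
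edges. For $X\subseteq V(G)$, the \emph{neighbours} of $X$ are the vertices
outside $X$ that are adjacent to $X$; they form the set $N_G(X)=N(X)$. We call
$X$ \emph{connected} if $G[X]$ is non-empty and connected, and we identify
components with their vertex sets. Two sets \emph{touch} if they intersect or
are adjacent.

The \emph{torso} $\torso GY$ of $Y\subseteq V(G)$ arises from $G[Y]$ by making
$N(D)$ a clique for every component $D$ of $G-Y$. The following facts are
immediate.
\begin{itemize}
\item[(T1)] If $Y\subseteq M$, then $\torso{\torso GM}{Y}=\torso GY$. For each
component $D$ of $G-Y$, either $D$ is a component of $G-M$, or $D\cap M$ is a
component of $\torso GM-Y$ whose neighbourhood in $\torso GM$ is $N_G(D)$.
\item[(T2)] If $X\subseteq Y$ and $\hat X$ is the union of $X$ and the adjacent
components of $G-Y$, then $N_{\torso GY}(X)=N_G(\hat X)$.
\end{itemize}

A \emph{tree decomposition} $(T,\beta)$ of $G$ assigns a \emph{bag}
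$\beta(t)\subseteq V(G)$ to each node of a tree $T$ so that each edge lies in a
bag and the nodes whose bags contain a given vertex form a non-empty subtree.
Its \emph{adhesion} is the largest size of the intersection of two adjacent
bags. Every clique lies in a bag.

We will build three tree decompositions by induction, and use the following
notion each time. Suppose we are given a family of \emph{admissible} vertex
sets that is closed under subsets. A set $C\subseteq V(G)$ is \emph{cleared} if
$G[C\cup N(C)]$ has a tree decomposition with admissible bags, one of which
contains $N(C)$. If $C$ is cleared, then so are the components of $G[C]$.
Attaching decompositions to a new bag $X\cap(C\cup N(C))$ gives the rule:
\begin{itemize}
\item[(C)] If $X\supseteq N(C)$ is admissible and all components of
$G[C\setminus X]$ are cleared, then $C$ is cleared.
\end{itemize}

\subsection{Logic}

The logic $\LC{}{}$ is first-order logic with the quantifiers
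$\exists^{\ge m}x$. We write $\LC kr$ for its formulas with at most $k$
variables and quantifier depth at most $r$.

Fix $n$. Formulas will only be evaluated in graphs of order at most $n$. Let
$\bar a$ be a tuple of vertices of $G$. A relation on $V(G)$ is
\emph{definable from $\bar a$} if it equals
$\{\bar v\mid G\models\varphi(\bar a,\bar v)\}$ for a $\LC{}{}$-formula $\varphi$
of quantifier depth $O(\log n)$ that has $O(1)$ variables besides those for
$\bar a$. The formula may depend on $G$ and $\bar a$, and its length is
unrestricted. We use three closure properties.
\begin{itemize}
\item[(D1)] Definability from $\bar a$ is preserved by Boolean combinations of
any length (in a fixed list of free variables) and by a bounded number of
quantifiers. In particular, a bounded number of vertices definable from
$\bar a$ may be used as extra parameters.
\item[(D2)] Suppose the vertex set and the edge relation of a graph $G'$ are
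definable in $G$ from $\bar a$. Then whatever is definable in $G'$ from $\bar b$
is definable in $G$ from $\bar a\bar b$. Indeed, when we relativise the
quantifiers and substitute for the edge relation, the quantifier depths add up.
\item[(D3)] For every $d$, the relation ``distance at most $d$'' is definable,
by repeated halving. Hence connectivity is definable.
\end{itemize}
The constants hidden in ``definable'' are absolute. Every definition below nests
these operations only a bounded number of times. In particular, when we build a
decomposition by induction, each bag is defined afresh from its own parameters,
without using the formulas from earlier steps of the induction.

\begin{definition}
A set of vertices and edges of $G$ is \emph{pinned by $\bar a$} if each of its
members, viewed as a set of one or two vertices, is definable from $\bar a$. It
is \emph{$p$-pinned} if it is pinned by a tuple of length at most $p$.
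\end{definition}

The ends of a pinned edge need not be pinned individually. The union of a
$p$-pinned and a $q$-pinned set is $(p+q)$-pinned. If $B$ is pinned by $\bar a$,
then the graph $G-B$, obtained by deleting the vertices and edges in $B$, is
definable from $\bar a$.

\subsection{The WL Algorithm}

Initially, $\WL k$ colours each $k$-tuple by its atomic type, that is, by the
equalities and adjacencies among its entries. An iteration appends to the colour
of $\bar u$ a multiset with one element for each vertex $v$. This element lists
the atomic type of $\bar uv$ and the colours of the $k$ tuples obtained by
replacing one entry of $\bar u$ with $v$.

The \emph{bijective $k$-pebble game} is played on two graphs $G,H$ of the same
order. In each round, Spoiler picks up one of $k$ pairs of pebbles, Duplicator
chooses a bijection $f\colon V(G)\to V(H)$, and Spoiler places the pair on $v$
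and $f(v)$ for some $v$. Spoiler wins as soon as the pebbles do not describe a
partial isomorphism.

\begin{theorem}[\cite{CFI92,Hel96,IL90}]\label{thm:game}
Spoiler can win the bijective $k$-pebble game within $r$ rounds from a position
$(\bar a,\bar b)$ if and only if a $\LC kr$-formula distinguishes $(G,\bar a)$
from $(H,\bar b)$. If a $\LC{k+1}r$-sentence distinguishes two graphs, then
$\WL k$ distinguishes them in $r$ iterations.
\end{theorem}

\subsection{Surfaces and Excluded Minors}

We refer to \cite{MT01} for background. Surfaces are compact and connected, and
have no boundary unless we say so. Embeddings need not be cellular, and faces
are open sets. Curves are piecewise linear and may intersect themselves. The
\emph{trace} of a curve in an embedded graph consists of the vertices on the
curve and the edges whose interior it meets. A contractible simple closed curve
bounds a disc, which is unique unless the surface is a sphere. A surface with
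$b\ge1$ boundary circles has Euler characteristic $\chi\le2-b$, and $\chi\le0$
unless it is a disc.

A graph $R$ is \emph{$(g,w)$-almost embeddable} if there is a set $A$ of at most
$w$ vertices, the \emph{apices}, such that $R-A=R_0\cup R_1\cup\dots\cup R_m$
with $m\le w$ and the following holds. The graph $R_0$ is embedded in a surface
of Euler genus at most $g$. The \emph{vortices} $R_1,\dots,R_m$ are pairwise
disjoint. There are disjoint closed discs $D_1,\dots,D_m$ such that $D_i$ meets
$R_0$ exactly in the common vertices $x_1,\dots,x_s$ of $R_0$ and $R_i$, which
lie on the boundary of $D_i$ in this order. Finally, $R_i$ has a path
decomposition $(B_1,\dots,B_s)$ with $x_j\in B_j$ and $|B_j|\le w$ for all $j$.

We call $G$ \emph{$(g,w)$-decomposable} if it has a tree decomposition of
adhesion at most $w$ in which the torso of each bag is a subgraph of a
$(g,w)$-almost embeddable graph.

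\begin{theorem}[\cite{RS03,GSW25}]\label{thm:gmst}
There is a polynomial $w$ such that every graph without a $K_h$-minor is
$(w(h),w(h))$-decomposable.
\end{theorem}

The structure theorem is due to Robertson and Seymour \cite{RS03}. The
polynomial bound is due to Gorsky, Seweryn, and Wiederrecht
\cite[Theorem~1.1]{GSW25}, and we need it only to make $k(h)$ a polynomial.
They state the theorem in terms of clique sums. The adhesion bound follows
because cliques in $(g,w)$-almost embeddable graphs have size polynomial in
$g+w$ \cite{JW13}.

\section{3-Connected Planar Graphs}\label{sec:planar}

By Whitney's theorem, a 3-connected planar graph has only one embedding in the
sphere, up to homeomorphism. We need two further results about these graphs.

\begin{theorem}[Verbitsky \cite{Ver07}; see {\cite[Theorem~5]{GK21}} for this form]
\label{thm:ver}
The vertex set of every 3-connected planar graph is $3$-pinned.
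\end{theorem}

\begin{theorem}[Mani \cite{Man71}]\label{thm:mani}
Every 3-connected planar graph is the graph of a convex $3$-dimensional polytope
such that each automorphism of the graph is induced by an isometry of the
polytope.
\end{theorem}

We will have to cross an unbounded number of planar pieces, and we cannot
afford three parameters for each. The next lemma makes them unnecessary.

\begin{lemma}\label{lem:axis}
Let $P$ be a 3-connected graph embedded in the sphere, and let $s,t$ be distinct
neighbours of a vertex $z$. There is a curve from $s$ to $t$ whose trace is
pinned by $(s,t,z)$ and which avoids $z$, the interiors of the edges at $z$, and
the faces incident with $z$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the group of automorphisms of $P$ that fix $s$, $t$ and $z$.
We first show that every $\mathcal A$-invariant vertex set is definable from
$(s,t,z)$. By Theorem~\ref{thm:ver}, there is a triple $\bar v$ from which each
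vertex $u$ is defined by a formula $\id_u(\bar x,y)$. Using (D1), let
$\delta(\bar x)$ say that each $\id_u(\bar x,\cdot)$ has a unique solution and
that the map sending $u$ to this solution is injective, preserves edges and
non-edges, and fixes $s,t,z$. Every $\sigma\in\mathcal A$ arises as such a map,
namely for $\bar x=\sigma(\bar v)$. Hence
$\exists\bar x\,(\delta(\bar x)\wedge\id_u(\bar x,y))$ defines the
$\mathcal A$-orbit of $u$, and unions of orbits are definable as well.

If $\mathcal A$ is trivial, any path from $s$ to $t$ in $P-z$ will do. Otherwise,
identify the sphere with the boundary of the polytope from
Theorem~\ref{thm:mani}. The vertices $s,t,z$ are not collinear, so they span a
plane $\Pi$, and the only non-trivial element of $\mathcal A$ is the reflection
in $\Pi$. By symmetry, $\Pi$ meets the interior of the polytope. It therefore
meets the sphere in the boundary of a convex polygon, and the edges $zs$ and
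$zt$ are two sides of this polygon. Let $\gamma$ be the arc from $s$ to $t$
formed by the other sides.

The reflection maps each vertex and each edge in the trace of $\gamma$ to
itself, so the trace is pinned by $(s,t,z)$. Suppose a point $q$ of $\gamma$
lies in a closed facet containing $z$. Then the segment $zq$ lies both in $\Pi$
and in the sphere, so it is part of $zs$ or $zt$. Thus $q\in\{s,t\}$.
\end{proof}

\section{Curves on Surfaces}\label{sec:curves}

We work with a variant of almost-embeddings that is preserved under minors. Some
vertices are drawn faithfully. The others occur in small labels, and these
labels sit on short non-contractible walks. In Section~\ref{sec:minors}, we
will create such walks by putting a crosscap into each vortex.

\begin{definition}
A \emph{$(g,w,\ell)$-scaffold} for a graph $R$ consists of a multigraph $J$
embedded in a surface $\Sigma$ of Euler genus between $1$ and $g$, a partition
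$V(J)=U\cup\Omega$ with $U\subseteq V(R)$, and a \emph{label}
$\lambda(j)\subseteq V(R)$ of size at most $w$ for each $j\in V(J)$, such that:
\begin{itemize}
\item[(S1)] $J[U]=R[U]$, $\lambda(u)=\{u\}$ for $u\in U$, and
$\lambda(\omega)\cap U=\emptyset$ for $\omega\in\Omega$.
\item[(S2)] For each $x\in V(R)$, the set $J_x=\{j\mid x\in\lambda(j)\}$ is
connected. If $xy\in E(R)$, then $J_x$ and $J_y$ touch.
\item[(S3)] Each $\omega\in\Omega$ lies on a non-contractible closed walk of
length at most $\ell$ in $J[\Omega]$.
\end{itemize}
A scaffold for a torso $R=\torso\Gamma Y$ is \emph{clean} if
$N_\Gamma(U)\subseteq Y$ and every non-empty subset of $U$ has at least three
neighbours in $\Gamma$.
\end{definition}

For the rest of this section, fix a graph $\Gamma$ and a clean
$(g,w,5)$-scaffold for $\torso\Gamma Y$. Definability refers to $\Gamma$. Let
$\Gamma_0=J[U]$. By cleanness, $\Gamma_0=\Gamma[U]$. Call a face of $\Gamma_0$
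\emph{wild} if it contains a vertex of $\Omega$. Every point of $J$ outside
$\Gamma_0$ lies in a wild face, and by (S3), every wild face contains a
non-contractible closed curve.

For a connected set $X\subseteq U$, let $F(X)$ be the face of $\Gamma_0-X$ that
contains $X$. It is the union of $X$ with the open edges and the faces of
$\Gamma_0$ incident with $X$. We call $X$ \emph{tame} if every closed curve in
$F(X)$ is contractible in $\Sigma$.

\begin{lemma}\label{lem:disc}
Let $X$ be tame. Then $N_\Gamma(X)\subseteq U$, and there is a closed disc
$\Delta\supseteq\Gamma_0[X]$ with $\Delta\cap J\subseteq\Gamma_0$ such that, if
$X$ is definable from $\bar a$, any two vertices $s,t\in X$ are joined by a
curve in $\Delta$ whose trace is $(|\bar a|+9)$-pinned.
\end{lemma}

\begin{proof}
\emph{The disc.} Remove from $F(X)$ a thin open regular neighbourhood of
$\Gamma_0-X$. This leaves a surface with boundary $S\supseteq\Gamma_0[X]$. Each
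boundary circle of $S$ is contractible and hence bounds a disc. If none of these
discs contained $S$, then $\Sigma$ would be $S$ with discs attached. Every closed
curve could then be pushed into $S$, and $\Sigma$ would be simply connected,
which it is not. So some boundary circle of $S$ bounds a disc
$\Delta\supseteq S$. Let $W=U\cap\Delta$. This set lies in the interior of
$\Delta$.

A face of $\Gamma_0$ that meets $\Delta$ either lies in $F(X)$, or it avoids
$\partial\Delta$ and lies in $\Delta$. In neither case is it wild. Hence
$\Delta\cap J\subseteq\Gamma_0$. In particular, no vertex of $W$ is adjacent in
$J$ to $\Omega$. By (S2) and cleanness, $N_\Gamma(W)\subseteq U$.

\emph{Defining $W$.} The circle $\partial\Delta$ runs along a single component
$O$ of $\Gamma_0-X$, which lies outside $\Delta$. Every edge that meets
$\partial\Delta$ joins $X$ to $O$. Therefore $\Gamma[W]$ is drawn in $\Delta$,
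and every edge of $\Gamma$ leaving $W$ joins $X$ to $O$. The graph $\Gamma[W]$
is connected, because a component avoiding $X$ would have no neighbours. Pick
$z\in O$, and let $O'$ be the component of $\Gamma-X$ containing $z$. Then
$O'\cap W=\emptyset$ and $N_\Gamma(W)\subseteq O'$. Thus $W$ is the component of
$\Gamma-O'$ containing $X$, and it is definable from $\bar az$.

\emph{The blocks.} We may assume $s\ne t$. Let $x_1,\dots,x_{m-1}$ be the cut
vertices of $\Gamma[W]$ that separate $s$ from $t$, in their natural order, and
put $x_0=s$ and $x_m=t$. Let $B_i$ be the block of $\Gamma[W]$ (a maximal
2-connected subgraph or a bridge) that contains $x_{i-1}$ and $x_i$. Among these
cut vertices, $x_i$ is determined by its distance from $s$ in $\Gamma[W]$. A
vertex of $W$ lies in $B_i$ if and only if no other single vertex separates it
from $\{x_{i-1},x_i\}$ in $\Gamma[W]$. So every $x_i$ and every $B_i$ is
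definable from $\bar azst$. It remains to join $x_{i-1}$ to $x_i$ for each $i$.
If $B_i$ is an edge, we follow this edge.

Otherwise, the outer cycle of $B_i$ bounds a closed disc $\Delta_i$ with
$B_i\subseteq\Delta_i\subseteq\Delta$. Each component of $\Gamma[W]-V(B_i)$ has
only one neighbour in $B_i$. If it were drawn in $\Delta_i$, this would be its
only neighbour in $\Gamma$, contrary to cleanness. Hence $\Delta_i\cap J=B_i$.

Call a vertex of $B_i$ a \emph{port} if it has a $\Gamma$-neighbour outside
$B_i$. All ports lie on $\partial\Delta_i$. By cleanness, after deleting at most
two vertices from $B_i$, every remaining component contains a port. In
particular, there are at least three ports. Let $P_i$ consist of $B_i$, the
vertex $z$, and an edge from $z$ to each port. As $B_i$ is 2-connected, it
follows that $P_i$ is 3-connected. It is definable from $\bar azst$. We embed it
in a sphere by gluing to $\Delta_i$ a second disc that contains $z$ and its
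edges.

For $1<i<m$, both $x_{i-1}$ and $x_i$ are ports, and Lemma~\ref{lem:axis} gives
a curve between them. This curve stays in $\Delta_i$. Its trace is pinned in
$P_i$ by $(x_{i-1},x_i,z)$, and hence in $\Gamma$ by $\bar azst$. For
$i\in\{1,m\}$, we pin all of $P_i$ with three more parameters by
Theorem~\ref{thm:ver}, and take any path in $B_i$.
\end{proof}

Cutting a surface along definable non-contractible curves is an idea from
\cite{Gro00,GK19}. We need such a curve through every vertex.

\begin{lemma}\label{lem:curve}
Every $v\in V(J)$ lies on a non-contractible closed curve $\gamma_v$ whose trace
in $\Gamma_0$ is $O(1)$-pinned and whose intersection with the rest of $J$ is a
subgraph of $J[\Omega]$ with at most five vertices.
\end{lemma}

\begin{proof}
For $v\in\Omega$, use (S3). Let $v\in U$, and let $X_r$ be the ball of radius
$r$ around $v$ in $\Gamma_0$. If $X_r$ is tame, then
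$\emptyset\ne N_\Gamma(X_r)\subseteq U$. In this case $X_{r+1}\ne X_r$, and $X_r$
is also the ball of radius $r$ in $\Gamma$, so it is definable from $v$. Hence
there is a least $r\ge0$ such that $X_r$ is not tame.

Take a non-contractible closed curve in $F(X_r)$ through $v$, in general
position. Slide each of its crossings with an edge of $\Gamma_0$ along that edge
to an end in $X_r$. The curve is now a concatenation of arcs, each with its ends
in $X_r$ and its interior in a face of $\Gamma_0$. For $a\in X_r$, fix a shortest
path $Q_a$ from $v$ to $a$ in $\Gamma_0$. For one of the arcs, say $\alpha$ from
$a$ to $b$, the closed curve $Q_a\alpha Q_b^{-1}$ is non-contractible.

If $r\ge1$, apply Lemma~\ref{lem:disc} to $X_{r-1}$. Except possibly for its last
edge, $Q_a$ lies in $\Gamma_0[X_{r-1}]$. Replace this part by the curve from the
lemma, and do the same for $Q_b$. These changes take place in a disc, so they
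preserve the homotopy class. We obtain curves $Q_a'$ and $Q_b'$ that meet $J$
only in $\Gamma_0$ and have $O(1)$-pinned traces. If $r=0$, the trivial curves
$Q_a'=Q_b'=v$ have these properties.

If the face containing the interior of $\alpha$ is not wild, let
$\gamma_v=Q_a'\alpha(Q_b')^{-1}$. If it is wild, there is an arc $\alpha'$ from
$a$ to some $\omega\in\Omega$ whose interior avoids $J$. Indeed, head from $a$
through the face towards a vertex of $\Omega$, and if an edge of $J$ is in the
way, continue alongside it to an end in $\Omega$. Let $\gamma_v$ follow
$Q_a'\alpha'$, go round the walk that (S3) provides for $\omega$, and return the
same way.
\end{proof}

\section{Decomposition along Curves}\label{sec:along}

The curves $\gamma_v$ may cross one another arbitrarily. We show that they
nevertheless give a tree decomposition. The planar case of the first lemma
adapts the use of Sperner's lemma by Pilipczuk and Siebertz \cite{PS21} and by
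Dujmovi\'c et al.\ \cite{DJMMUW20}.

\begin{lemma}\label{lem:rooted}
Let $H$ be a graph of Euler genus $g$, let $\rho\in V(H)$, and for each vertex
$v$, let $Q_v$ be a path from $v$ to $\rho$. Then $H$ has a tree decomposition in
which each bag is covered by at most $2g+12$ of these paths.
\end{lemma}

\begin{proof}
Consider first a plane graph whose outer face is bounded by a triangle
$a_1a_2a_3$, with a path from each inner vertex that ends at its first vertex on
the triangle. We claim that the inner vertices can be partitioned into parts,
each covered by three of the paths, such that identifying each part to a single
vertex gives a graph of tree width at most $3$.

We use induction on the number of inner vertices and may assume that there is
at least one. Add edges to obtain a triangulation. Give $a_i$, and all vertices
whose path ends in $a_i$, the colour $i$. By Sperner's lemma, some inner face
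has all three colours. Let $A$ be the set of inner vertices on the paths that
start at the inner vertices of this face. Then $A$ is connected and adjacent to
each $a_i$. Make $A$ a part and contract it. Together with $a_1,a_2,a_3$, it
forms a $K_4$, and every other vertex lies in one of the three inner faces of
this $K_4$. Apply the induction hypothesis to these three triangles, cutting each
path off where it first meets its triangle. The three quotients are glued to the
$K_4$ along triangles, so the claim follows.

If $g=0$, add two vertices that form a facial triangle with $\rho$. The claim
gives a decomposition whose bags are covered by $12$ paths.

If $g>0$, embed $H$ cellularly in a surface $\Sigma$ of Euler genus $g$. Modulo
$2$, every cycle is the sum, over its edges $uv$, of the closed walks formed by
$Q_u$, $uv$ and $Q_v$. So $g$ of these walks form a basis of
$H_1(\Sigma;\mathbb Z_2)$. Their union $K$ is connected and contains $\rho$, and
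$V(K)$ is covered by $2g$ paths. Let $f$ be the number of faces of $K$. Their
boundaries span an $(f-1)$-dimensional space of null-homologous cycles.
Therefore the cycle space of $K$ has dimension
\[
|E(K)|-|V(K)|+1\ \ge\ g+f-1 .
\]
On the other hand, $2-g=|V(K)|-|E(K)|+\sum_F\chi(F)$, where $F$ ranges over the
faces of $K$. Hence $\sum_F\chi(F)\ge f$, and all faces are discs. Collapsing $K$
to a point thus turns $\Sigma$ into spheres that share one point. So the graph
obtained from $H$ by contracting $V(K)$ is planar. Apply the planar case to it,
with the contracted vertex as the root, and put $V(K)$ into every bag in place of
that vertex.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $H$ be a multigraph embedded in a surface $\Sigma$ of Euler genus at most
$g$. Let $\mathcal P$ be a family of connected subgraphs that covers $V(H)$, and
suppose each member contains a non-contractible cycle. Then $H$ has a tree
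decomposition in which each bag is covered by at most $7g+12$ members of
$\mathcal P$.
\end{lemma}

\begin{proof}
Call a set admissible if at most $7g+12$ members cover it. Consider a connected
set $C$ and pairwise disjoint members $P_1,\dots,P_b$ that cover $N(C)$, each
disjoint from $C$ and adjacent to $C$. We prove by induction on $|C|$ that $C$ is
cleared. The case $b=0$ then gives the lemma.

First, $b\le g$. To see this, choose a non-contractible cycle in each $P_i$, and
remove thin open regular neighbourhoods of these cycles from $\Sigma$. The
component $S$ containing $C$ borders each of the neighbourhoods, so
$\chi(S)\le2-b$. Each component of the closure of $\Sigma\setminus S$ has
non-empty boundary and contains one of the cycles. It is therefore not a disc
and has $\chi\le0$. Hence $2-g\le\chi(\Sigma)\le2-b$.

Suppose some member $P$ lies within $C$. Then $N(C)\cup V(P)$ is admissible. The
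induction hypothesis applies to each component of $H[C\setminus V(P)]$, together
with those of $P_1,\dots,P_b,P$ that are adjacent to it. By (C), the set $C$ is
cleared.

Otherwise, each $v\in C$ has a path to $N(C)$ inside a single member. In the
subgraph induced by $C$ and the $P_i$, contract each $P_i$, and identify the
resulting vertices to one vertex $\rho$. Each identification costs at most one
handle, so the new graph has Euler genus at most $3g$. Apply
Lemma~\ref{lem:rooted}, delete $\rho$, and add $N(C)$ to all bags. Each bag is
now covered by $6g+12+b$ members.
\end{proof}

Applied to our curves, the lemma gives bags that contain pinned edges as well as
pinned vertices. Most of the next proof is concerned with removing the edges.

\begin{lemma}\label{lem:surface}
If $\torso\Gamma Y$ has a clean $(g,w,5)$-scaffold, where $w\ge1$, then it has a
tree decomposition whose bags are $O(gw)$-pinned in $\Gamma$.
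\end{lemma}

\begin{proof}
Let $R=\torso\Gamma Y$. Regard the union of $J$ and the curves $\gamma_v$ from
Lemma~\ref{lem:curve} as an embedded multigraph $J'$ in which the curves are
closed walks. We place new vertices only on the curves, and none in the interior
of an edge of $J$ outside $\Gamma_0$. Lemma~\ref{lem:cover} gives a tree
decomposition of $J'$ whose bags are covered by $O(g)$ curves.

Let $E_0$ be the set of edges of $\Gamma_0$ that are subdivided in $J'$. Let
$R^\bullet$ arise from $R$ by subdividing each $e\in E_0$ with one vertex, which
we also call $e$. Give a new vertex of $J'$ the label $\{e\}$ if it lies on
$e\in E_0$, and the empty label otherwise. Then (S2) holds for $J'$ and
$R^\bullet$. So replacing each vertex in a bag by its label gives a tree
decomposition of $R^\bullet$. By Lemma~\ref{lem:curve}, its bags are $p$-pinned
sets of vertices and edges of $\Gamma$, where $p=O(gw)$.

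A \emph{piece} is a component of $R^\bullet-B'$, where $B'$ is a bag or empty. A
vertex $x\in Y$ of a piece $Q$ is an \emph{exit} of $Q$ if there is an edge
$e=xy\in E_0$ with $e,y\notin Q$. Let $Q^\circ$ be $Q\cap Y$ without the exits.
Then:
\begin{itemize}
\item[(a)] Each vertex of $N_R(Q^\circ)$ is an exit of $Q$ or lies in
$N_{R^\bullet}(Q)$.
\item[(b)] If $Q_1\subseteq Q$, then $Q_1^\circ\subseteq Q^\circ$.
\item[(c)] If $\bar a$ pins $N_{R^\bullet}(Q)$, then $\bar a$ and any one vertex
of $Q\cap Y$ pin the exits of $Q$.
\end{itemize}
Statements (a) and (b) follow from the definition. For (c), recall that the ends
of edges in $E_0$ have no neighbours outside $Y$. Hence, for any
$B\subseteq V(R^\bullet)$, two vertices of $Y\setminus B$ are connected in
$R^\bullet-B$ if and only if they are connected in $\Gamma-B$. An exit is
therefore the only end of a pinned edge that is connected to the chosen vertex in
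$\Gamma-N_{R^\bullet}(Q)$.

Call the $(p+3)$-pinned subsets of $Y$ admissible. We show by induction on $|Q|$
that $Q^\circ$ is cleared in $R$ for every piece $Q$. For the components of
$R^\bullet$, which have no exits, this gives the lemma.

There is a bag $B$ that meets $Q$ and contains $N_{R^\bullet}(Q)$: among the
bags meeting $Q$, take the one closest to $B'$ in the tree, or any of them if
$B'=\emptyset$. Let $\bar a$ pin $B$, with $|\bar a|\le p$. The components of
$R^\bullet[Q\setminus B]$ are components of $R^\bullet-B$, and they are smaller
than $Q$.

Call two distinct components of $R^\bullet-B$ \emph{twins} if they have the same
non-empty set of neighbours in $E_0$. Each $e\in E_0$ has just two neighbours in
$R^\bullet$. So a component has at most one twin, and an edge of $R$ that leaves
the union of two twins ends in $B$.

The exits of a component without a twin are pinned by $\bar a$ alone. Indeed, let
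$x$ be such an exit, witnessed by $e=xy$. Then $e\in B$, so it suffices to tell
$x$ from $y$. This is clear if $y\in B$. Otherwise, the components of $x$ and $y$
are distinct and are not twins. So there is an $f\in B\cap E_0$ such that exactly
one of $x,y$ is connected in $\Gamma-B$ to an end of $f$, and this property is
definable from $\bar a$.

Let $X$ consist of $N_R(Q^\circ)$, of $B\cap Y$, and of the exits of all
components of $R^\bullet-B$ without a twin. By (a) and (c), $X$ is
$(p+1)$-pinned. By (C), it is enough to clear each component $D$ of
$R[Q^\circ\setminus X]$. If $D$ meets a component of $R^\bullet-B$ without a
twin, then it lies in that component by (a), and we put $X_D=X$. Otherwise, $D$
lies in the union of two twins, and we let $X_D$ be $X$ together with their
exits. By (c), $X_D$ is admissible.

In both cases, each component $D'$ of $R[D\setminus X_D]$ meets $Q_1^\circ$ for a
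component $Q_1$ of $R^\bullet[Q\setminus B]$ all of whose exits are in $X_D$. By
(a) and (b), we have $N_R(Q_1^\circ)\subseteq X_D$ and
$Q_1^\circ\subseteq Q^\circ\setminus X_D$. So $D'$ is a component of
$R[Q_1^\circ]$ and is cleared by the induction hypothesis. By (C), $D$ is
cleared.
\end{proof}

\section{Decomposition of Graphs with an Excluded Minor}\label{sec:minors}

To obtain clean scaffolds, we first remove, in a definable way, parts of the
graph that have at most three neighbours. The construction is related to Grohe's
quasi-4-connected components \cite{Gro16}. The requirement of two neighbours in
its second step resembles the one in the tri-separations of Carmesin and Kurkofka
\cite{CK23}.

\begin{lemma}\label{lem:reduce}
Let $G$ be a graph and $Z\subseteq V(G)$. There is a set $M\supseteq Z$,
definable from the vertices in $Z$, such that $\Gamma=\torso GM$ has the
following properties.
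\begin{itemize}
\item[\rm(R1)] Every component of $G-M$ has at most three neighbours.
\item[\rm(R2)] There are disjoint connected sets $G_x\ni x$ in $G$, for $x\in M$,
such that $G_x$ and $G_y$ are adjacent whenever $xy\in E(\Gamma)$.
\item[\rm(R3)] Every non-empty $X\subseteq M\setminus Z$ has at least three
neighbours in $\Gamma$.
\item[\rm(R4)] If such an $X$ has exactly three neighbours, then
$\Gamma[X\cup N_\Gamma(X)]$, together with a triangle on $N_\Gamma(X)$, can be
drawn in a closed disc bounded by this triangle.
\end{itemize}
\end{lemma}

\begin{proof}
Call a connected set that avoids $Z$ \emph{thin} if it has at most two
neighbours. Let $M_1$ be the set of vertices in no thin set. It is definable from
$Z$ by (D1)--(D3). Let $K$ be a maximal thin set, and suppose a neighbour of $K$
lies in a thin set $K'$. Then $K\cup K'$ is connected and $K\not\subseteq K'$, so
$N(K')$ meets $K$. As $N(K)$ also meets $K'$, the union is thin, a contradiction.
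Hence the components of $G-M_1$ are thin.

The graph $G_1=\torso G{M_1}$ satisfies (R2), by contracting each of these
components that has two neighbours into one of them. It satisfies (R3) as well,
because by (T2) the vertices of a violating set would lie in thin sets.

From now on, we work in $G_1$. Call $K\subseteq M_1\setminus Z$ \emph{thick} if
$|N(K)|=3$ and each vertex of $N(K)$ has at least two neighbours in $K$. The set
$K$ need not be connected, but by (R3) each of its components has neighbourhood
$N(K)$.

If two thick sets $K,K'$ touch, then their union is thick. By (R3), it suffices
to check that $|N(K\cup K')|\le3$. If the sets intersect, submodularity gives
\[
|N(K\cup K')|\le|N(K)|+|N(K')|-|N(K\cap K')|\le3 .
\]
If they are disjoint, some vertex of $N(K)\cap K'$ has two neighbours in $K$.
Then $|N(K)\setminus K'|\le2$ and $|N(K')\setminus K|\le1$.

So the maximal thick sets are pairwise disjoint and non-adjacent. Let $M$ be the
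set of vertices of $M_1$ in no thick set. A vertex $x$ lies in a thick set if and
only if, for some $3$-element set $S$, the union of the components of $G_1-S$
that avoid $Z$ contains $x$ and contains two neighbours of each vertex of $S$.
Hence $M$ is definable. By (T1), property (R1) holds, and $\Gamma$ arises from
$G_1[M]$ by adding a triangle on $N(K)$ for each maximal thick set $K$.
Property (R3) passes from $G_1$ to $\Gamma$ by (T2).

For (R2), let $K$ be a maximal thick set. The graph $G_1[K\cup N(K)]$ has minimum
degree at least $2$, so it contains a cycle. Two vertices cannot separate this
cycle from $N(K)$, since a remaining vertex of the cycle would lie in a subset of
$K$ with at most two neighbours. By Menger's theorem, three disjoint paths join
the cycle to $N(K)$. So we can create the triangle on $N(K)$ by contracting
subsets of $K$ into its three vertices.

We prove (R4) by induction on $|X|$. Let $N_\Gamma(X)=\{a,b,c\}$, and let
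$\hat X$ be the union of $X$ and the adjacent maximal thick sets. By (T2), its
neighbours in $G_1$ are $a,b,c$. It meets $M$, so it is not thick. Thus one of
its neighbours, say $a$, has only one neighbour $a'$ in $\hat X$. Then $a$ is
adjacent to none of those thick sets, so $a'\in X$, and $a'$ is the only
$\Gamma$-neighbour of $a$ in $X$. The set $X\setminus\{a'\}$ is empty or has the
neighbours $a',b,c$. Draw it inside the triangle $a'bc$, and add $a$ outside so
that $abc$ bounds the outer face.
\end{proof}

The next lemma uses the familiar device of representing a vortex by a path along
its disc; compare \cite{Gro03}.

\begin{lemma}\label{lem:scaffold}
Let $w\ge1$. Every minor of a graph that is $(g,w)$-almost embeddable without
apices has a $(g+w+1,w,3)$-scaffold.
\end{lemma}

\begin{proof}
For the almost embeddable graph itself, start with $J=R_0$. For each vortex, draw
the path $x_1\dots x_s$ along the boundary of its disc, and draw a new vertex
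$\rho$ inside the disc, adjacent to all $x_j$. Add a crosscap next to $\rho$, and
a loop at $\rho$ through the crosscap. Put $\rho$ and the $x_j$ into $\Omega$,
with $\lambda(\rho)=\emptyset$ and $\lambda(x_j)=B_j$. All other vertices of $J$
form $U$. One more crosscap ensures that the surface is not a sphere. This is a
scaffold as required.

Scaffolds survive the minor operations with the same parameters. To delete a
vertex or an edge of $R[U]$, delete it from $J$. To delete another vertex, remove
it from all labels. Deleting another edge requires no change. Now consider the
contraction of an edge $xy$. If $x,y\in U$, contract it in $J$ and remove
parallel edges within $U$. If $x,y\notin U$, identify $x$ and $y$ in the labels.
If $x\in U$ and $y\notin U$, then by (S2) there is an edge $x\omega$ of $J$ with
$y\in\lambda(\omega)$. Contract it into $\omega$, which keeps its label.
Contracting an edge that is not a loop changes neither the surface nor the
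homotopy classes of walks, so (S3) is preserved.
\end{proof}

\begin{lemma}\label{lem:clean}
Let $\Gamma$ and $Z$ satisfy {\rm(R3)} and {\rm(R4)}, and suppose that
$\torso\Gamma{Y_0}$ has a $(g,w,3)$-scaffold. Then we can add some components of
$\Gamma-Y_0$ to $Y_0$ to obtain a set $Y$ such that $\torso\Gamma Y$ has a clean
$(g+|Z|,w,5)$-scaffold.
\end{lemma}

\begin{proof}
To \emph{demote} a vertex of $U$ is to move it to $\Omega$ without changing its
label. This preserves (S1) and (S2). Consider each $z\in Z$ in turn. If $z\in U$,
demote it. If $z$ lies in a component of $\Gamma-Y_0$ with a neighbour in $U$,
demote one such neighbour. Each time, restore (S3) by adding a crosscap and a
loop through it. Then demote all vertices that lie on non-contractible triangles
of $J[U]$. We now have a $(g+|Z|,w,3)$-scaffold. Call a component $L$ of
$\Gamma-Y_0$ a \emph{flap} if $\emptyset\ne N(L)\subseteq U$. Neither $U$ nor any
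flap meets $Z$.

Each triangle $T$ of $J[U]$ bounds a unique closed disc $\Delta_T$. By (S3), this
disc contains no vertex of $\Omega$. As $J[U]$ is simple, a triangle that meets
the interior of $\Delta_T$ lies in $\Delta_T$. Hence any two of these discs are
nested or have disjoint interiors.

For a flap $L$, the set $N(L)$ is a clique of $J[U]$ with at least three
vertices. Choose a triangle $T$ in it with $\Delta_T$ maximal. We claim that
$N(L)\subseteq\Delta_T$. Suppose $x\in N(L)$ lies outside $\Delta_T$, and
consider the $K_4$ formed by $T$ and $x$. The discs of its four triangles cannot
have pairwise disjoint interiors, since they would form a sphere. So one of them
contains another, and hence the whole $K_4$. It then properly contains
$\Delta_T$, a contradiction.

Now let $T$ range over the triangles of $J[U]$ whose discs are maximal. Let $X_T$
consist of the vertices in the interior of $\Delta_T$ and the vertices of all
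flaps $L$ with $N(L)\subseteq\Delta_T$. Two maximal discs share at most two
vertices, so every flap lies in exactly one $X_T$. By (S2), all neighbours in
$\torso\Gamma{Y_0}$ of an interior vertex are vertices of $U$ in $\Delta_T$. It
follows that $N_\Gamma(X_T)\subseteq V(T)$. If $X_T\ne\emptyset$, then (R3) and
(R4) allow us to erase the interior of $\Delta_T$ and to draw $X_T$ there, with
all edges of $\Gamma$ incident with it. Do this for all $T$, add the vertices of
the flaps to $U$, and let $Y$ be the union of $Y_0$ and the flaps.

Suppose $u\in U$ is adjacent to a component $L$ of $\Gamma-Y$. Since $L$ is not a
flap, $u$ is adjacent in $\torso\Gamma{Y_0}$ to a vertex outside $U$. By (S2), it
has a $J$-neighbour in $\Omega$. Demote all such $u$ at once. Then (S3) holds
with $\ell=5$, and $N_\Gamma(U)\subseteq Y$. Finally, delete all edges of $J[U]$
that are not edges of $\Gamma$; they are not edges of $\torso\Gamma Y$ either.

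An edge of $\torso\Gamma Y$ with an end in some $X_T$ is an edge of $\Gamma$ and
has been drawn. Every other edge of $\torso\Gamma Y$ is an edge of
$\torso\Gamma{Y_0}$ and is represented as before. So (S1) and (S2) hold. The
scaffold is clean by (R3), because $U\cap Z=\emptyset$.
\end{proof}

We come to the decomposition theorem. The induction keeps a boundary small by
splitting it evenly, a standard technique of Robertson and Seymour \cite{RS91}.

\begin{theorem}\label{thm:dec}
Let $w\ge3$, and suppose that every induced subgraph of $G$ is
$(g,w)$-decomposable. Then $G$ has a tree decomposition in which every bag is
$O((g+w)w)$-pinned.
\end{theorem}

\begin{proof}
Call a set admissible if it is $c(g+w)w$-pinned in $G$, where $c$ is a
sufficiently large absolute constant. We show by induction on $|C|$ that every
connected set $C$ with $|N(C)|\le4w+1$ is cleared. Applying this to the
components of $G$ proves the theorem.

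Pick $v\in C$, and let $Z_0=N(C)\cup\{v\}$. The graph $G_C=G[C\cup N(C)]$ is
definable from the vertices in $Z_0$. Take a tree decomposition that witnesses
its $(g,w)$-decomposability. Like every tree decomposition, it has a bag $B$ such
that each component of $G_C-B$ contains at most $|Z_0|/2\le2w+1$ vertices of
$Z_0$. Each such component has at most $w$ neighbours. Let $A\subseteq B$ be the
set of apices for this bag, and put $G'=G_C-A$ and $Z=Z_0\setminus A$.

Apply Lemma~\ref{lem:reduce} to $G'$ and $Z$ to obtain $M$, $\Gamma$ and the sets
$G_x$. The graph $\Gamma$ is definable in $G$ from the $O(w)$ vertices in
$A\cup Z_0$. Let
\[
Y_0=\{x\in M\mid G_x\cap B\ne\emptyset\}.
\]
For a component $L$ of $\Gamma-Y_0$, the set $\bigcup_{x\in L}G_x$ is connected
and avoids $B$, so it lies in a component $D$ of $G_C-B$. For every
$y\in N_\Gamma(L)$, the connected set $G_y$ touches $D$ and meets $B$, so it
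meets $N_{G_C}(D)$. Consequently,
\begin{equation}\label{eq:small}
|N_\Gamma(L)|\le w\qquad\text{and}\qquad|L\cap Z|\le2w+1 .
\end{equation}
Each $N_{G_C}(D)$ is a clique in $\torso{G_C}B$, and a connected set of $G'$ that
meets $B$ does so in a connected set of $\torso{G_C}B-A$. Thus $\torso\Gamma{Y_0}$
is a minor of $\torso{G_C}B-A$, with the branch sets $G_x\cap B$.

By Lemmas~\ref{lem:scaffold} and~\ref{lem:clean}, there is a set $Y$ such that
$\torso\Gamma Y$ has a clean $(O(g+w),w,5)$-scaffold and all components $L$ of
$\Gamma-Y$ satisfy \eqref{eq:small}. By Lemma~\ref{lem:surface} and (D2), the
graph $\torso\Gamma Y=\torso{G'}Y$ has a tree decomposition whose bags are
$O((g+w)w)$-pinned in $G$. Add $A\cup Z_0$ to every bag. The resulting bags are
admissible and contain $N(C)$.

By (T1), (R1) and \eqref{eq:small}, each component of $G'-Y$ has at most $w$
neighbours in $G'$ and contains at most $2w+1$ vertices of $Z$. Its neighbours
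form a clique of $\torso{G'}Y$, so they lie in one bag. Every component $C'$ of
$G_C-(Y\cup A\cup Z_0)$ lies in such a component. Hence $C'$ has at most
$w+(2w+1)+|A|\le4w+1$ neighbours in $G$, all of them in one bag. As
$C'\subseteq C\setminus\{v\}$, it is cleared by the induction hypothesis.
Attaching the decompositions for all $C'$ shows that $C$ is cleared.
\end{proof}

\section{Identification}\label{sec:ident}

It remains to pass from the decomposition to a sentence. As in
\cite{GV06,GK21}, we use separators to descend to ever smaller parts of the
graph. The balancing step goes back to Bodlaender \cite{Bod88}. No bound on the
adhesion is needed, because a few pebbles fix a whole bag.

\begin{lemma}\label{lem:ident}
Let $p\ge1$. If an $n$-vertex graph $G$ has a tree decomposition with $p$-pinned
bags, then a $\LC{O(p)}{O(p\log n)}$-sentence characterises $G$ up to
isomorphism.
\end{lemma}

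\begin{proof}
We may assume that no bag is contained in another, so that the tree $T_0$ of the
decomposition has at most $n$ nodes. The tree $T_0$ itself has a rooted tree
decomposition of height at most $\log n$ with bags of size at most $4$. Indeed,
given a subtree with at most two neighbours in $T_0$, form a bag from these
neighbours, a centroid of the subtree and, if there are two neighbours, the
median of these three nodes. Each remaining component of the subtree is at most
half as large and has at most two neighbours, so we can recurse. Now replace the
nodes of $T_0$ by their bags, and add a new root with an empty bag. We obtain a
rooted tree decomposition $(T,\beta)$ of $G$ of height at most $\log n+1$ in
which each $\beta(t)$ is pinned by a tuple $\bar a_t$ of length at most $4p$.

Let $H\not\cong G$ have order $n$. We describe a strategy for Spoiler in the
bijective pebble game. Call a position \emph{consistent} if the two pebbled
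tuples satisfy the same formulas of quantifier depth at most $c\log n$ with at
most $c$ additional variables, where $c$ is a sufficiently large absolute
constant. From an inconsistent position, Spoiler wins with $c$ more pebbles in
$c\log n$ more rounds. So suppose that all positions below are consistent.

If $\bar a_t$ is pebbled, the formula defining a vertex of $\beta(t)$ has a
unique solution in $H$. This gives an injection
$\varphi_t\colon\beta(t)\to V(H)$. For sets $C\subseteq V(G)\setminus\beta(t)$
and $C'\subseteq V(H)\setminus\varphi_t(\beta(t))$, a \emph{$t$-isomorphism} is
an isomorphism $f\colon G[C]\to H[C']$ such that
\[
xy\in E(G)\iff f(x)\varphi_t(y)\in E(H)\qquad\text{for all }x\in C,\ y\in\beta(t).
\]
Spoiler maintains a node $t$, with $\bar a_t$ pebbled, and two sets $C,C'$ that
are not $t$-isomorphic. At the start, $t$ is the root, $C=V(G)$ and $C'=V(H)$.
Later, $C$ and $C'$ are components of $G-\beta(t)$ and $H-\varphi_t(\beta(t))$,
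marked by one pair of pebbles. At all times, $t$ has a child $u$ such that $C$ is
covered by the bags of the subtree rooted at $u$. In particular,
$N(C)\subseteq\beta(t)\cap\beta(u)$.

Spoiler pebbles $\bar a_u$. By consistency and (D1)--(D3), we have $|C|=|C'|$,
and $\varphi_t\cup\varphi_u$ is a well-defined partial isomorphism that maps
$N(C)$ onto $N(C')$ and $C\cap\beta(u)$ onto $C'\cap\varphi_u(\beta(u))$. So the
sets $D=C\setminus\beta(u)$ and $D'=C'\setminus\varphi_u(\beta(u))$ have the same
size, and they are unions of components of $G-\beta(u)$ and
$H-\varphi_u(\beta(u))$, respectively.

These components cannot be paired off by $u$-isomorphisms, since such maps would
combine with $\varphi_u$ to a $t$-isomorphism from $C$ to $C'$. Hence the
components of some $u$-isomorphism type cover more vertices of $D$ than of $D'$.
Whatever bijection Duplicator chooses, Spoiler can pebble a vertex in a component
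of $D$ of this type whose image is in no component of $D'$ of this type. By
consistency, the image lies in $D'$. Spoiler continues with $u$ and the two newly
marked components, and the old pebbles are free again. The new component of $G$
avoids $\beta(u)$, so it is covered by the subtree at a child of $u$.

This cannot go on beyond the height of $T$. So Spoiler reaches an inconsistent
position within $(4p+1)(\log n+1)$ rounds, using at most $8p+2$ pairs of pebbles.
By Theorem~\ref{thm:game}, some $\LC{O(p)}{O(p\log n)}$-sentence holds in $G$ and
fails in $H$. Take the conjunction of these sentences over all isomorphism types
of $H$, together with the statement that there are exactly $n$ vertices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:logic}]
If $G$ has no $K_h$-minor, then neither have its induced subgraphs. By
Theorems~\ref{thm:gmst} and~\ref{thm:dec}, $G$ has a tree decomposition with
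$h^{O(1)}$-pinned bags. Apply Lemma~\ref{lem:ident}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:tc}]
The theorem follows from Theorems~\ref{thm:logic} and~\ref{thm:game}. For fixed
$k$, logspace-uniform $\mathsf{TC}^1$ circuits can carry out $O(\log n)$
iterations of $\WL k$ and compare the colourings \cite{GV06}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:genus}]
Every graph of Euler genus at most $g$ is $(g,3)$-decomposable, with a single
bag. Theorem~\ref{thm:dec} gives a tree decomposition with $O(g+1)$-pinned bags.
Apply Lemma~\ref{lem:ident} and Theorem~\ref{thm:game}.
\end{proof}

\section{Conclusion}

On every proper minor-closed class, the WL algorithm of a fixed dimension
identifies all graphs in logarithmically many iterations, and the dimension is
polynomial in the order of the excluded minor. The reason is that these graphs
have tree decompositions whose bags, though large, can be named vertex by vertex
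from a few parameters.

Our polynomial inherits a very large degree from Theorem~\ref{thm:gmst}, while
the lower bound is quadratic. It would be interesting to know whether dimension
$O(h^2)$ suffices. Our formulas depend on the graph, so they do not give the
uniform definable canonisation of \cite{Gro17}. We leave open whether graphs with
an excluded minor can be canonised in $\mathsf{NC}$, and whether their
isomorphism problem can be solved in logarithmic space.

\end{document}
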